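# $G_2$-instantons on cylinders over Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $G_2$-instantons on $\mathbb R\times Z$ which join distinct stable bundles over a simply connected Calabi–Yau threefold $Z$. Donaldson and Segal proposed counting such instantons in order to define a holomorphic bundle over Calabi–Yau moduli space. The ingredients are a compact curve of stable bundles and a deformation of the threefold which only finitely many of them survive. We show that the instantons of small energy between the surviving bundles are regular and correspond bijectively to the short saddle connections of a translation surface. As an application, for an open set of quintic threefolds we obtain $\mathrm{SO}(3)$-instantons for a dense set of phases, and a moduli space consisting of exactly one regular point.

## 1 Introduction

In [Flo88], Floer built a homology theory from the flat connections on a $3$-manifold and the instantons on the cylinder which join them. The article [DT98] suggested analogues in higher dimensions. On a Calabi–Yau threefold $(Z,\omega,\Omega)$, flat connections are replaced by stable bundles, whose count was defined in [Tho00]. The flow lines are $G_2$-instantons on $\mathbb R\times Z$.

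Donaldson and Segal described in [DS11, Section 4] what structure these flow lines should produce. Each phase $\theta$ gives a $G_2$-structure on $\mathbb R\times Z$, defined by $\omega$ and $e^{-i\theta}\Omega$. Instantons between rigid bundles are expected to occur on walls of real codimension one in the space of parameters. Their numbers should determine the transition functions of a holomorphic bundle over the Calabi–Yau moduli space. This leaves two basic problems: to show that such instantons exist, and to determine a non-empty moduli space of them, so that it can be counted. To our knowledge, neither has been done for any threefold with holonomy $\mathrm{SU}(3)$.

The closest known examples are of a different kind. The solutions in [HILP10] are found using symmetry, on cylinders over homogeneous nearly Kähler manifolds, where the $G_2$-structure has torsion. Those in [SE15] are pulled back from asymptotically cylindrical Calabi–Yau threefolds, and have a single end with cross-section $T^2\times\mathrm{K3}$. For compact $G_2$-manifolds there are gluing constructions, see [Wal13, SEW15].

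We solve both problems. Suppose that a moduli space of stable bundles on $Z_0$ has a component $M$ which is a smooth compact curve. A deformation $Z_s$ in the direction $\sigma$ defines a holomorphic $1$-form $\alpha_\sigma$ on $M$, which vanishes at the bundles that deform to first order. Our main result is the following (cf. Theorem 4.12):

**Theorem.** *Assume that $M$ has genus at least two and that $\alpha_\sigma$ has simple zeros. There exists $e_0>0$ such that for $s=\varepsilon\sigma$ with $\varepsilon>0$ small there is a translation surface $\Sigma_s$, homeomorphic to $M$, whose cone points $p_i$ correspond to rigid Hermitian Yang–Mills connections $A_i$ on $Z_s$, and which has the following properties.*

*Every saddle connection from $p_i$ to $p_j$ of length $L$ and direction $\theta$ gives a regular $G_2$-instanton on $\mathbb R\times Z_s$ from $A_i$ to $A_j$ of energy $L$ and phase $\theta$. Conversely, every non-constant $G_2$-instanton of energy at most $e_0$ which has some $A_i$ as a limit comes from a unique saddle connection.*

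Here, $e_0$ does not depend on $\varepsilon$, while the diameter of $\Sigma_s$ is of order $\varepsilon$. We apply the theorem to rank two bundles associated with lines on a quintic (cf. Corollary 5.5):

**Corollary.** *There is a non-empty open set of smooth quintic threefolds $Z$ with the following properties. For a dense set of phases, $\mathbb R\times Z$ carries a regular $G_2$-instanton with structure group $\mathrm{SO}(3)$ joining two distinct rigid stable bundles. For one such pair of bundles and one topological class, the moduli space of $G_2$-instantons modulo translation is a single regular point.*

The corresponding Donaldson–Segal count is therefore $\pm1$, whatever sign convention is used. Above the energy $e_0$ we prove existence but no classification. In particular, we do not construct the whole bundle proposed in [DS11].

Several ideas in the proof have appeared before. For curves in place of bundles, the form $\alpha_\sigma$ goes back to Clemens, see [Cle05] and [COGS12, Section 1.5]. The wall-crossing theory of closed holomorphic $1$-forms in finite dimensions is studied in [KS24]. We split a perturbation into a part tangent to a moduli space and a transverse part, as in the gluing theorems of [Wal17, Pla24]. The transverse part is eliminated by the Lyapunov–Perron method, cf. [Mie88, Sak90], and [MMR94] for centre manifolds in four-dimensional gauge theory. What makes an exact answer possible here is that the Chern–Simons functional defines a translation structure on the resulting invariant surface, and that this structure does not depend on the phase.

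Section 2 collects background material. In Section 3 we write the instanton equation in coordinates near $M$. In Section 4 we solve it, show that no solutions of small energy are missed, and prove the main theorem. Section 5 treats the quintic.

## 2 Background

### 2.1 Gauge Theory on Cylinders

**Definition 2.1.** A *Calabi–Yau threefold* is a compact simply connected complex threefold $Z$ with a Kähler form $\omega$ and a holomorphic $3$-form $\Omega$ which at every point can be written as $\omega=\sum dx_j\wedge dy_j$ and $\Omega=dz_1\wedge dz_2\wedge dz_3$.

For $\theta\in\mathbb R/2\pi\mathbb Z$, the cylinder $\mathbb R\times Z$ has the torsion-free $G_2$-structure
$$\varphi_\theta=dt\wedge\omega+\operatorname{Re}(e^{-i\theta}\Omega),\qquad \psi_\theta=*\varphi_\theta=\tfrac12\omega^2-dt\wedge\operatorname{Im}(e^{-i\theta}\Omega).\tag{2.2}$$
Let $P$ be the $\mathrm{PU}(r)$-bundle of a Hermitian vector bundle over $Z$.

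**Definition 2.3.** A connection $\mathbb A$ on the pullback of $P$ to $\mathbb R\times Z$ is a *$G_2$-instanton of phase $\theta$* if $F_{\mathbb A}\wedge\psi_\theta=0$.

Such connections are Yang–Mills. In temporal gauge $\mathbb A$ is a path $A(t)$, and the equation reads
$$F_A\wedge\omega^2=0,\qquad \dot A=V(A):=*\big(F_A\wedge\operatorname{Re}(e^{-i\theta}\Omega)\big).\tag{2.4}$$
Equivalently, $V\wedge\frac12\omega^2=F_A\wedge\operatorname{Im}(e^{-i\theta}\Omega)$. The Bianchi identity gives $d_AV\wedge\omega^2=0$ and $d_A^*V=0$. Thus $V$ is tangent to the constraint in (2.4) and orthogonal to the gauge orbits. If the constraint holds, then pointwise
$$|V|^2=4|F_A^{0,2}|^2,\qquad |F_A|^2\operatorname{vol}=-\langle F_A\wedge F_A\rangle\wedge\omega+|V|^2\operatorname{vol}.\tag{2.5}$$

For every $\theta$, the constant solutions are the Hermitian Yang–Mills (HYM) connections. Since $Z$ is simply connected, those with trivial stabiliser correspond to stable bundles $E$, see [UY86, LT95]. We call them *rigid* if $H^1(\operatorname{End}E)=0$.

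The *Chern–Simons form* on the space of connections is
$$\mathcal C_A(a)=-\int_Z\langle a\wedge F_A\rangle\wedge\Omega.$$
By Stokes' theorem it is closed and descends to the quotient by the gauge group. Let $I$ act on $1$-forms by $I\,dx_j=dy_j$, that is, as multiplication by $i$ on their $(0,1)$-parts. The two formulae for $V$ give
$$e^{-i\theta}\mathcal C_A(a)=\langle V,a\rangle_{L^2}+i\langle IV,a\rangle_{L^2}.\tag{2.6}$$

**Definition 2.7.** The *energy* of a $G_2$-instanton is $\mathcal E(\mathbb A)=\int_{\mathbb R}\|\dot A\|^2_{L^2}\,dt$. It goes *from $A_-$ to $A_+$* if $A(t)\to A_\pm$ modulo gauge, in $L^2_6$, as $t\to\pm\infty$. Two instantons are *equivalent* if they differ by a gauge transformation and a translation in $t$.

By (2.6) we have
$$\int_{\mathbb R}\mathcal C_A(\dot A)\,dt=e^{i\theta}\mathcal E(\mathbb A).\tag{2.8}$$
So the energy and phase of a non-constant instanton are determined by its *topological class*, the homotopy class of the path $[A(t)]$ relative to its ends.

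**Definition 2.9.** A non-constant $G_2$-instanton of finite energy with rigid limits is *regular* if $(0,\dot A)$ spans the $L^2$-kernel of the operator
$$L_{\mathbb A}(\xi,b)=\big(d_{\mathbb A}^*b,\ d_{\mathbb A}\xi+*(\psi_\theta\wedge d_{\mathbb A}b)\big)$$
on $(\Omega^0\oplus\Omega^1)(\mathbb R\times Z,\operatorname{Ad}P)$.

This operator is self-adjoint, and $\partial_\theta*(F_{\mathbb A}\wedge\psi_\theta)=\dot A$. Hence a regular instanton is cut out transversely when $\theta$ is allowed to vary.

### 2.2 Translation Surfaces

**Definition 2.10.** A *translation surface* is a closed connected surface $\Sigma$ with a non-empty finite set of *cone points*, together with charts $u$ to $\mathbb C$ on their complement which differ by translations. We require that near each cone point $u=\text{const}+\zeta^2$ for some chart $\zeta$ centred at that point. A *saddle connection* is an oriented straight segment between cone points with no cone point in its interior.

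We give $\Sigma$ the metric $|du|$. It is locally $\mathrm{CAT}(0)$, so saddle connections which are homotopic relative to their ends are equal.

**Theorem 2.11** ([MT02, Section 1] and [Mas88, Mas90]). *Let $\Sigma$ be a translation surface.*

1. *For all but countably many directions, every ray leaving a cone point in that direction is dense.*
2. *There are $c_1,c_2>0$ such that, for large $L$, the number of saddle connections of length at most $L$ lies between $c_1L^2$ and $c_2L^2$.*

**Lemma 2.12.** *If $\Sigma$ has at least two cone points, then the directions of the saddle connections with distinct ends are dense.*

*Proof.* It suffices to approximate a direction as in Theorem 2.11(1). We may take it to be $0$. Given $\delta>0$, follow a horizontal ray from a cone point $p_1$ until it is within $\delta$ of another cone point $p_2$, and then join it to $p_2$.

Replace the charts $u$ by $\lambda\operatorname{Re}u+i\operatorname{Im}u$. This does not change the set of saddle connections, and for small $\lambda>0$ our path has length at most $2\delta$. A shortest path from $p_1$ to $p_2$ in the new metric begins with a saddle connection with distinct ends, along which $\operatorname{Im}u$ changes by at most $2\delta$. Its original length is bounded below independently of $\delta$. So it, or its reverse, has direction $\mathcal O(\delta)$. ∎

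## 3 Curves of Stable Bundles

### 3.1 Ingredients for the Construction

**Assumption 3.1.** We are given a smooth family $Z_s=(Z,\omega,\Omega_s)$ of Calabi–Yau threefolds, where $s$ lies near the origin of a Euclidean space $S$. We are also given a connected component $M$ of the moduli space of stable bundles on $Z_0$. As a complex space, $M$ is a smooth compact curve of genus at least two.

By Yau's theorem and Moser's argument, any polarised family of complex structures can be written with $\omega$ fixed. We identify $M$ with a manifold of gauge equivalence classes of HYM connections on $P$ and give it the $L^2$-metric. Then $T_mM=H^1(\operatorname{End}E_m)$, with complex structure $I$.

Write $\mathcal C_s$ for the Chern–Simons form of $Z_s$. The form $\mathcal C_0$ vanishes at the points of $M$. For $\sigma\in S$ define
$$\alpha_\sigma=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\mathcal C_{\varepsilon\sigma}|_M.\tag{3.2}$$

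**Proposition 3.3.** *The form $\alpha_\sigma$ is holomorphic and depends complex linearly on the Kodaira–Spencer class of $\sigma$. It vanishes at $m$ if and only if $E_m$ extends to first order in the direction $\sigma$.*

*Proof.* It is closed because each $\mathcal C_s$ is closed. The derivative of $\Omega_s$ is the sum of a $(3,0)$-form and $\kappa\lrcorner\,\Omega_0$, where $\kappa$ represents the Kodaira–Spencer class. Let $B$ be the HYM connection of $E_m$. As $F_B$ has type $(1,1)$, we get
$$\alpha_\sigma(a)=\pm\int_Z\langle a^{0,1}\wedge(\kappa\lrcorner F_B)\rangle\wedge\Omega_0.$$
So $\alpha_\sigma$ has type $(1,0)$ and is holomorphic.

The class of $\kappa\lrcorner F_B$ is the trace-free part of the product of the Kodaira–Spencer and Atiyah classes. This product is the obstruction to extending $E_m$, see [HT10], and its trace vanishes because $H^2(\mathcal O)=0$. The last claim now follows from Serre duality. ∎

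### 3.2 The Instanton Equation near $M$

From now on $\varepsilon=|s|$. Constants $c$ and the symbol $\mathcal O$ are uniform in $s$ and $\theta$. We write $\|\cdot\|_0$ and $\|\cdot\|_1$ for the Sobolev norms $L^2_5$ and $L^2_6$ on $Z_0$. Let $\mathcal X$ be the space of gauge equivalence classes of $L^2_6$-connections satisfying $F_A\wedge\omega^2=0$. It does not depend on $s$ or $\theta$.

Let $B$ represent $m\in M$. If we identify real $1$-forms with their $(0,1)$-parts, the Hodge decomposition for $\bar\partial_B$ becomes
$$\Omega^1(\operatorname{Ad}P)=\mathcal H_m\oplus W_m\oplus d_B\Omega^0\oplus Id_B\Omega^0.\tag{3.4}$$
Here $\mathcal H_m\cong T_mM$ is the harmonic space and $W_m$ is the image of $\bar\partial_B^*$. The spaces $W_m$ form a bundle $W\to M$ with a connection $\nabla$ given by orthogonal projection.

For $s=0$, the linearisation of $V$ at $B$ is $D_ma=*(d_Ba\wedge\operatorname{Re}(e^{-i\theta}\Omega_0))$. This operator is formally self-adjoint and satisfies $|D_ma|=2|\bar\partial_Ba^{0,1}|$. It therefore vanishes on $W_m^\perp$ and preserves $W_m$. On $W_m$ its square is four times the Dolbeault Laplacian, which is invertible there.

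**Proposition 3.5.** *A neighbourhood of $M$ in $\mathcal X$ has coordinates $(m,w)$, where $w$ is a small element of the $L^2_6$-completion of $W_m$. In these coordinates, (2.4) modulo gauge is equivalent to*
$$\dot m=f(m,w),\qquad \nabla_tw=D_mw+g(m,w).\tag{3.6}$$
*The maps $f$ and $g$ are smooth in $(m,w,s,\theta)$, and $g$ takes values in $L^2_5$. For $s=0$ they vanish along $w=0$ together with their first derivatives in $w$. For $s=\varepsilon\sigma$ we have $f(\cdot,0)=\varepsilon v_\sigma+\mathcal O(\varepsilon^2)$ in $C^1(M)$, where $v_\sigma$ is defined by*
$$e^{-i\theta}\alpha_\sigma=\langle v_\sigma,\cdot\rangle+i\langle Iv_\sigma,\cdot\rangle.\tag{3.7}$$

*Proof.* The linearised constraint vanishes on the first three summands of (3.4). For $a=w+Id_B\eta$, the constraint on $B+a$ reads $d_B^*d_B\eta=Q(a,a)$, where $Q$ is pointwise bilinear. By the implicit function theorem it has a unique small solution $\eta=\mathcal O(\|w\|_1^2)$. Set $A(m,w)=B+w+Id_B\eta$. The slice theorem, cf. [DK90, Section 4.2], and the tubular neighbourhood theorem show that this defines coordinates on $\mathcal X$.

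Locally on $M$, choose smooth representatives $B$ and a trivialisation of $W$. The equation for $\eta$ shows that the derivative $dA(x,y)$ extends boundedly to $y\in L^2_5$. A connection $A(m(t),w(t))+\xi\,dt$ is a $G_2$-instanton precisely if
$$dA(\dot m,\dot w)-d_A\xi=V(A).$$
Both sides lie in the kernel of the linearised constraint at $A$. For small $w$, the projection onto the first three summands of (3.4) is injective on this kernel.

After projecting, the left hand side is a linear map of $(\dot m,\dot w,\xi)\in T_mM\oplus L^2_5\oplus L^2_6$. It depends smoothly on $(m,w)$, and for $w=0$ it is an isomorphism onto the $L^2_5$-completion of these three summands. Inverting it gives (3.6).

For $s=0$ we have $V(A)=D_mw+\mathcal O(\|w\|_1^2)$ with $D_mw\in W_m$, which gives the vanishing statement. Finally, $f(m,0)$ is the harmonic part of $V(B)=\mathcal O(\varepsilon)$. The metrics of $Z_s$ and $Z_0$ differ by $\mathcal O(\varepsilon)$, so (2.6) and (3.2) give the last claim. ∎

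In order to subtract solutions lying over different points of $M$, we put all fibres into one space.

**Lemma 3.8.** *The bundle $W$ embeds $L^2$-isometrically into a trivial bundle with fibre $\Omega^1(\operatorname{Ad}P)^{\oplus n}$. The orthogonal projections $\Pi_m$ onto $W_m$ are pseudodifferential operators of order zero. The operators $D_m$ extend to invertible self-adjoint elliptic operators of order one which commute with $\Pi_m$. Both families are smooth.*

*Proof.* Cover $M$ by $n$ open sets with smooth representatives $B_j(m)$, and choose subordinate functions with $\sum\chi_j^2=1$. Map $w$ to $(\chi_j(m)w_j)_j$, where $w_j$ represents $w$ in the $j$-th gauge. The entries of $\Pi_m$ are then products of cut-off functions, gauge transformations and Hodge projections.

Extend $D_m$ by $(1-\Pi_m)\Lambda(1-\Pi_m)$, where $\Lambda=(1+\Delta)^{1/2}$ for a fixed connection Laplacian $\Delta$. The extension is self-adjoint and injective. The principal symbol of its square is positive on both the image and the kernel of the symbol of $\Pi_m$. So it is elliptic, and hence invertible. ∎

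Let $H_0$ and $H_1$ be the completions of $\Omega^1(\operatorname{Ad}P)^{\oplus n}$ in $\|\cdot\|_0$ and $\|\cdot\|_1$. We absorb the difference $\dot w-\nabla_tw$, which is bilinear in $f$ and $w$, into $g$. We then extend $f$ and $g$ to all small $w\in H_1$ by composing with $\Pi_m$. This gives the system
$$\dot m=f(m,w),\qquad \dot w-D_mw=g(m,w).\tag{3.9}$$
Last, embed $M$ in a Euclidean space and extend $f,g,D$ using the nearest point projection and a cut-off. By Proposition 3.5, the second derivatives of $f$ and $g$ are bounded and
$$|f|+\|g\|_0\le c(\varepsilon+\|w\|_1^2),\qquad \|df\|+\|dg\|\le c(\varepsilon+\|w\|_1).\tag{3.10}$$

Because (3.6) is tangent to $W$, a solution of (3.9) satisfies $(1-\Pi_m)g=\dot\Pi_m\Pi_mw$. Hence $w^\perp=(1-\Pi_m)w$ satisfies
$$\dot w^\perp-D_mw^\perp=-\dot\Pi_mw^\perp.\tag{3.11}$$

## 4 The Construction of Instantons

The operator $D_m$ is unbounded above and below, so (3.9) cannot be solved as an initial value problem. We solve it on the whole real line at once.

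### 4.1 Linear Estimates

Let
$$\mathfrak X=L^2_1(\mathbb R,H_1)\cap L^2_2(\mathbb R,H_0),\qquad \mathfrak Y=L^2_1(\mathbb R,H_0),\qquad \rho_T(t)=\frac1{\cosh\mu(t-T)}.$$

**Proposition 4.1.** *There exist $\mu,\delta_1,c>0$ such that, for every $C^1$-path $m$ in $M$ with $|\dot m|\le\delta_1$ and every $T\in\mathbb R$, the operator $\partial_t-D_m:\rho_T^{-1}\mathfrak X\to\rho_T^{-1}\mathfrak Y$ is invertible and*
$$\|\rho_Tw\|_{\mathfrak X}\le c\|\rho_T(\partial_t-D_m)w\|_{\mathfrak Y}.$$

*Proof.* First let $m$ be constant. For a uniformly equivalent inner product on $H_0$, the operator $D_m$ is self-adjoint with domain $H_1$. Thus $\|(i\tau-D_m)w\|^2=\tau^2\|w\|^2+\|D_mw\|^2$ for real $\tau$. By Plancherel's theorem, $\partial_t-D_m:\mathfrak X\to\mathfrak Y$ has a uniformly bounded inverse.

For general $m$, choose compactly supported functions $\beta_j(t)=\beta(t/l-j)$ with $\sum_{j\in\mathbb Z}\beta_j^2=1$, where $l\ge1$. The operator
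$$\sum_j\beta_j\,(\partial_t-D_{m(jl)})^{-1}\beta_j$$
is uniformly bounded. It is a left and right inverse up to errors involving $\dot\beta_j$ and $\beta_j(D_m-D_{m(jl)})$, which have norm at most $c(l^{-1}+l\delta_1)$. Taking $l$ large and then $\delta_1$ small proves the claim without weights. Conjugation by $\rho_T$ adds the term $\mu\tanh\mu(t-T)$, which can be absorbed for small $\mu$. ∎

We fix this $\mu$ from now on.

### 4.2 Deforming to Genuine Solutions

**Definition 4.2.** Let $\mathfrak B_\delta$ be the set of $w$ with $\sup_T\|\rho_Tw\|_{\mathfrak X}\le\delta$. A solution of (3.9) on $\mathbb R$ is *small* if $w\in\mathfrak B_{\delta_0}$, where $\delta_0$ is the constant from the next proposition.

**Proposition 4.3.** *There exists $\delta_0>0$ such that the following holds for small $\varepsilon>0$.*

1. *For each $m_0\in M$ there is a unique small solution with $m(0)=m_0$. It satisfies $w(t)\in W_{m(t)}$.*
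2. *The map $h(m_0):=w(0)$ satisfies $\|h\|_{C^{0,1}(M,H_1)}\le c\varepsilon$.*
3. *If $(x,y)$ solves the linearisation of (3.9) along a small solution and $\rho_0y\in\mathfrak X$, then $\|\rho_0y\|_{\mathfrak X}\le c\varepsilon|x(0)|$.*

*Proof.* Let $\varepsilon\le\delta$, with $\delta$ small. For $w\in\mathfrak B_\delta$, let $m$ solve $\dot m=f(m,w)$ with $m(0)=m_0$. Then $|\dot m|\le c(\varepsilon+\delta^2)\le\delta_1$, so we can define
$$\Phi(w)=(\partial_t-D_m)^{-1}g(m,w).$$
By (3.10) and Proposition 4.1 we have $\|\rho_T\Phi(w)\|_{\mathfrak X}\le c(\varepsilon+\delta^2)$ for all $T$. Hence there are $c_0$ and $\delta_0$ such that $\Phi$ preserves $\mathfrak B_\delta$ whenever $c_0\varepsilon\le\delta\le\delta_0$.

Take a second pair $(m_0',w')$, with corresponding $m'$ and $\Phi'$. Put $x=m-m'$ and $y=w-w'$. Then $|\dot x|\le c\delta(|x|+\|y\|_1)$. If $c\delta\le\mu/2$, the inequalities of Gronwall and Young give
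$$\|\rho_0x\|_{L^2_1}\le c\big(|x(0)|+\delta\|\rho_0y\|_{\mathfrak X}\big).\tag{4.4}$$
Moreover,
$$(\partial_t-D_m)(\Phi w-\Phi'w')=g(m,w)-g(m',w')+(D_m-D_{m'})\Phi'w'.$$
By the fundamental theorem of calculus, the right hand side has the form $R_1(t)x+R_2(t)y$. By (3.10) and the bound on second derivatives, the operator-valued functions $R_1,R_2$ have $L^2_1$-norm at most $c\delta$ on every unit interval. Multiplication is bounded on $L^2_1$ of an interval. Summing over intervals and using (4.4), we find
$$\|\rho_0(\Phi w-\Phi'w')\|_{\mathfrak X}\le c\delta\big(|x(0)|+\|\rho_0y\|_{\mathfrak X}\big).\tag{4.5}$$

The set $\mathfrak B_\delta$ is complete for the norm $\|\rho_0\cdot\|_{\mathfrak X}$. After decreasing $\delta_0$, (4.5) with $m_0=m_0'$ shows that $\Phi$ is a contraction. So there is a unique fixed point in $\mathfrak B_{\delta_0}$, and it lies in $\mathfrak B_{c_0\varepsilon}$. Applying Proposition 4.1 to (3.11) gives $\|\rho_0w^\perp\|_{\mathfrak X}\le c\varepsilon\|\rho_0w^\perp\|_{\mathfrak X}$, so $w^\perp=0$. This proves (1).

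For two small solutions, (4.5) with $\delta=c_0\varepsilon$ gives $\|\rho_0y\|_{\mathfrak X}\le c\varepsilon|x(0)|$, which proves (2). A solution of the linearised system also satisfies $|\dot x|\le c\varepsilon(|x|+\|y\|_1)$ and $(\partial_t-D_m)y=R_1x+R_2y$, with the same bounds. The same estimates therefore prove (3). ∎

Translates of small solutions are small. So the small solutions are exactly the paths $(m(t),h(m(t)))$, where $m$ is an integral curve of the Lipschitz vector field $v(m):=f(m,h(m))$.

By Proposition 3.5, the derivatives of $f(m,w)-f(m,0)$ in $m$ and $w$ are $\mathcal O(\varepsilon^2)$ and $\mathcal O(\varepsilon)$ respectively when $\|w\|_1\le c\varepsilon$. Therefore, for $s=\varepsilon\sigma$,
$$\|v-\varepsilon v_\sigma\|_{C^{0,1}}\le c\varepsilon^2.\tag{4.6}$$

Each small solution defines a $G_2$-instanton. In temporal gauge it is of class $C^1$, so it is gauge equivalent to a smooth one by elliptic regularity. Its curvature is bounded on $\mathbb R\times Z$, and hence so are all covariant derivatives of its curvature.

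### 4.3 Instantons of Small Energy

We now exclude other solutions, including solutions which are close to bubbling. Fix $\mathcal U=\{\|w\|_1<r_0\}\subset\mathcal X$. We choose $r_0$ so small that the closure of $\mathcal U$ lies in our chart and contains no HYM connections on $Z_0$ other than those in $M$. This is possible because such a connection satisfies $\|D_mw\|_0\le c\|w\|_1^2$.

**Proposition 4.7.** *There exists $e_0>0$ such that, for small $\varepsilon$, every $G_2$-instanton on $\mathbb R\times Z_s$ with $\mathcal E(\mathbb A)\le e_0$ and $[A(t_0)]\in\mathcal U$ for some $t_0$ is a small solution.*

*Proof.* Let $\delta>0$. We claim that if $e_0$ and $\varepsilon$ are small, then $[A(t)]\in\mathcal U$ for $|t-t_0|\le1$, and $w$ has norm at most $\delta$ in $C^2([t_0-1,t_0+1],H_1)$. The claim can then be applied again at $t_0\pm1$, and so on. For suitable $\delta$ this gives $w\in\mathfrak B_{\delta_0}$.

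Suppose that the claim fails for a sequence $\mathbb A_n$ with $t_0=0$, $s_n\to0$, energies $\mathcal E_n\to0$ and convergent phases. By (2.5), $\|F_{A_n(t)}\|^2_{L^2}$ is a topological constant plus $\|\dot A_n(t)\|_{L^2}^2$.

Let $\chi$ be a cut-off function on $Z$ which equals $1$ on a ball of radius $\varrho$, is supported in the ball of radius $2\varrho$, and has $|d\chi|\le c/\varrho$. Put
$$q_n(t)=-\int_Z\chi\,\langle F_{A_n}\wedge F_{A_n}\rangle\wedge\omega,\qquad\text{so that}\qquad \dot q_n=2\int_Zd\chi\wedge\langle\dot A_n\wedge F_{A_n}\rangle\wedge\omega.$$
Connections in $\mathcal U$ have uniformly bounded curvature, so $|q_n(0)|\le c\varrho^6$. By the Cauchy–Schwarz inequality, $|q_n(t)|\le c\varrho^6+c\varrho^{-1}\mathcal E_n^{1/2}$ for $|t|\le3$. Using (2.5) again, every ball $B_\varrho$ with centre in $[-2,2]\times Z$ satisfies
$$\varrho^{-3}\int_{B_\varrho}|F_{\mathbb A_n}|^2\le c\varrho^4+c\varrho^{-3}\mathcal E_n^{1/2}.$$

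Fix $\varrho$ small and let $n$ be large. Then the right hand side is below the threshold in the $\epsilon$-regularity theorem for Yang–Mills connections, see [Nak88] and [Tia00, Theorem 2.2.1]. That theorem bounds $|F_{\mathbb A_n}|$ by $c\varrho^{-2}$ on $[-2,2]\times Z$.

By [Uhl82] and elliptic regularity, a subsequence converges smoothly modulo gauge on $[-1,1]\times Z$. The limit has zero energy, so it is the pullback of an HYM connection on $Z_0$. This connection lies in the closure of $\mathcal U$, and therefore in $M$. Thus $w_n\to0$ in $C^2([-1,1],H_1)$, a contradiction. ∎

### 4.4 The Translation Structure

From now on $s=\varepsilon\sigma$, where $\sigma$ lies in a compact set $K$ of unit vectors for which $\alpha_\sigma$ has only simple zeros. Write $j_\theta:M\to\mathcal X$ for the map $m\mapsto(m,h(m))$ constructed with phase $\theta$.

The error in the next lemma vanishes wherever $v$ does. This is what gives control near the cone points.

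**Lemma 4.8.** *If $(x,y)$ is tangent to $\mathcal X$ at $j_\theta(m)$ and $\|y\|_0\le c\varepsilon|x|$, then*
$$e^{-i\theta}\mathcal C_s(x,y)=\langle v,x\rangle+i\langle Iv,x\rangle+\mathcal O(\varepsilon|v||x|).\tag{4.9}$$

*Proof.* Let $A=B+\mathcal O(\varepsilon)$ represent $j_\theta(m)$, and let $b_x\in\mathcal H_m$ represent $x$. Modulo $d_A\Omega^0$, the vector $(x,y)$ is represented by a $1$-form which equals $b_x+\mathcal O(\varepsilon|x|)$ in $L^2$.

By Proposition 4.3(2), this applies to the velocity of the small solution through $m$. Hence $V(A)+d_A\xi=b_v+\mathcal O(\varepsilon|v|)$ for some $\xi$. Now $V(A)$ is orthogonal to $d_A\xi$ on $Z_s$, and $b_v$ is orthogonal to $d_B\xi$ on $Z_0$. Taking the inner product with $d_A\xi$ and using $\|\xi\|_{L^2_1}\le c\|d_A\xi\|_{L^2}$ gives $d_A\xi=\mathcal O(\varepsilon|v|)$. So $V(A)=b_v+\mathcal O(\varepsilon|v|)$, and (2.6) proves the claim. ∎

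**Proposition 4.10.** *Let $\varepsilon$ be small.*

1. *The vector field $v$ has exactly one zero $p_i$ near each zero of $\alpha_\sigma$, and no others. The points $p_i$ and the HYM connections $[A_i]=j_\theta(p_i)$ do not depend on $\theta$.*
2. *The local primitives of $j_\theta^*\mathcal C_s$ make $M$ into a translation surface with cone points $p_i$. Up to an isomorphism fixing the $p_i$, this surface $\Sigma_s$ does not depend on $\theta$.*
3. *There is a homeomorphism from the rescaled surface $\varepsilon^{-1}\Sigma_s$ to $(M,|\alpha_\sigma|)$ which maps cone points to zeros and has bi-Lipschitz constant $1+\mathcal O(\varepsilon)$.*

*Proof.* Define $\gamma=\varepsilon^{-1}e^{i\theta}(\langle v,\cdot\rangle+i\langle Iv,\cdot\rangle)$. This is a $(1,0)$-form, and $\|\gamma-\alpha_\sigma\|_{C^{0,1}}\le c\varepsilon$ by (3.7) and (4.6). Near a zero of $\alpha_\sigma$ choose a coordinate $z$ with $\alpha_\sigma=2z\,dz$. By the contraction principle, $\gamma$ has a unique zero $z_i=\mathcal O(\varepsilon)$ there, and
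$$\gamma=\big(2(z-z_i)+\mathcal O(\varepsilon|z-z_i|)\big)dz.$$
Outside these discs $\gamma$ does not vanish. A zero of $v$ gives a constant small solution, that is, an HYM connection. This is a small solution for every phase, which proves (1).

Let $u$ be the composition of $j_\theta$ with a local primitive of $\varepsilon^{-1}\mathcal C_s$. It is Lipschitz. The map $h$ is differentiable almost everywhere, and there Lemma 4.8 gives $du=\gamma+\mathcal O(\varepsilon|\gamma|)$. Away from the zeros, $u$ therefore differs from a primitive of $\alpha_\sigma$ by $\mathcal O(\varepsilon)$ in $C^{0,1}$. So it is a bi-Lipschitz chart on discs of a fixed size.

Near $z_i$ write $u=u(z_i)+(z-z_i)^2+R$. Then $|dR|\le c\varepsilon|z-z_i|$, and so $|R|\le c\varepsilon|z-z_i|^2$. It follows that
$$\zeta=(z-z_i)\Big(1+\frac{R}{(z-z_i)^2}\Big)^{1/2}$$
satisfies $\|\zeta-z\|_{C^{0,1}}\le c\varepsilon$. Thus $\zeta$ is a chart and $u=u(z_i)+\zeta^2$. The functions $\varepsilon u$ therefore define a translation surface. For (3), use the map $z\mapsto\zeta(z)$ near each zero and interpolate to the identity on a fixed annulus.

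It remains to compare two phases $\theta$ and $\theta'$. Join $j_\theta(m)$ to $j_{\theta'}(m)$ by the straight segment in $W_m$, and let $k(m)$ be the integral of $\varepsilon^{-1}\mathcal C_s$ over it. The segment has length $\mathcal O(\varepsilon)$, and $\mathcal C_s=\mathcal O(\varepsilon)$ along it. Hence $k=\mathcal O(\varepsilon)$. Also $k(p_i)=0$ by (1).

Since $\mathcal C_s$ is closed, $u'=u+k$ is a local primitive for $\theta'$ whenever $u$ is one for $\theta$. Away from the zeros consider the maps $(u')^{-1}\circ u$, and near the zeros consider $(\zeta')^{-1}\circ\zeta$. They are all $\mathcal O(\varepsilon)$-close to the identity. They all pull $u'$ back to $u$, where near $p_i$ we use $k(p_i)=0$. Therefore they agree on overlaps and define a map of translation surfaces. Exchanging $\theta$ and $\theta'$ gives its inverse. ∎

### 4.5 Regularity

**Proposition 4.11.** *For small $\varepsilon$, the connections $A_i$ are rigid, and every non-constant small solution of finite energy from some $A_i$ to some $A_j$ is regular.*

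*Proof.* A harmonic infinitesimal deformation of $A_i$ gives a constant solution $(x,y)$ of the linearisation of (3.9). Proposition 4.3(3) gives $\|y\|_1\le c\varepsilon|x|$. The first linearised equation then reads $0=\varepsilon\nabla_xv_\sigma+\mathcal O(\varepsilon^2|x|)$. The zeros of $v_\sigma$ are non-degenerate, so $x=0$ and $y=0$. Thus $A_i$ is rigid.

Now let $(\xi,b)$ be in the $L^2$-kernel of $L_{\mathbb A}$. By elliptic estimates it tends to zero at infinity together with all derivatives. Applying $d_{\mathbb A}^*$ to the second component gives $d_{\mathbb A}^*d_{\mathbb A}\xi=0$, so $\xi=0$. Hence $b$ solves the linearised instanton equation. Its restrictions to the slices $\{t\}\times Z$ define a solution $(x,y)$ of the linearisation of (3.9) with $\rho_0y\in\mathfrak X$. After subtracting a multiple of $\dot A$ from $b$, we may assume that $x(0)$ is orthogonal to $v(m(0))\neq0$.

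By (2.6), the local primitives of $\operatorname{Im}(e^{-i\theta}\mathcal C_s)$ are first integrals of (2.4). Linearising this identity shows that $\operatorname{Im}(e^{-i\theta}\mathcal C_s(x,y))$ is independent of $t$. It tends to zero at infinity, so it vanishes. By Proposition 4.3(3) we may apply Lemma 4.8 at $t=0$, and we obtain
$$|\langle Iv,x(0)\rangle|\le c\varepsilon|v||x(0)|.$$
As $M$ is a surface, $x(0)$ is a multiple of $Iv$. Hence $x(0)=0$. Proposition 4.3(3) gives $y\equiv0$, and then $x\equiv0$.

So $b$ is tangent to the gauge orbit on each slice, that is, $b=d_{\mathbb A}\xi_1+\xi_2\,dt$. The linearised equation gives $d_A\xi_2\wedge\omega^2=0$, whence $\xi_2=0$. The first eigenvalue of $d_A^*d_A$ is uniformly positive along the solution, so $\xi_1\in L^2$. Integrating $d_{\mathbb A}^*b=0$ against $\xi_1$ gives $b=0$. ∎

### 4.6 The Correspondence

**Theorem 4.12.** *In the situation of Assumption 3.1, let $K\subset S$ be a compact set of unit vectors $\sigma$ for which $\alpha_\sigma$ has only simple zeros. There exist $e_0,\varepsilon_0>0$ such that the following holds for $s=\varepsilon\sigma$ with $\sigma\in K$ and $0<\varepsilon<\varepsilon_0$. The connections $A_i$ from Proposition 4.10 define pairwise distinct rigid stable bundles on $Z_s$, and:*

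1. *Every saddle connection of $\Sigma_s$ from $p_i$ to $p_j$ of length $L$ and direction $\theta$ determines a regular $G_2$-instanton on $\mathbb R\times Z_s$ from $A_i$ to $A_j$ of energy $L$ and phase $\theta$. Different saddle connections give inequivalent instantons.*
2. *Every non-constant $G_2$-instanton of any phase, which has energy at most $e_0$ and has some $A_i$ as a limit, is equivalent to one of these.*

*Proof.* Fix $\theta$ and realise $\Sigma_s$ using $j_\theta$. By (2.6), the derivative of a translation chart along a small solution is $e^{i\theta}\|\dot A\|^2_{L^2}$. So the non-constant orbits of $v$ run along straight lines of direction $\theta$, and their length equals their energy.

The field $v$ is Lipschitz and vanishes exactly at the cone points. Hence the interior of a saddle connection of direction $\theta$ is a single orbit, which converges to its two ends. Conversely, an orbit of finite length converges at both ends, necessarily to zeros of $v$, so it is the interior of a saddle connection. Different orbits have different images in $\mathcal X$. Together with Proposition 4.11, this proves (1).

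An instanton as in (2) meets $\mathcal U$, because $[A_i]\in\mathcal U$. By Proposition 4.7 it is a small solution, and hence an orbit of $v$ of finite length. ∎

## 5 Examples

### 5.1 Stable Bundles Coming from Lines on a Quintic

Let $Z\subset\mathbb{CP}^4$ be a smooth quintic, with its Ricci-flat Kähler form in the hyperplane class. A line $\ell\subset Z$ is cut out by three linear forms. They define a sheaf $E_\ell$ by
$$0\to E_\ell\to\mathcal O_Z^{\oplus3}\to\mathcal I_\ell(1)\to0.\tag{5.1}$$
As $\ell$ is smooth of codimension two, $E_\ell$ is a vector bundle of rank two. We have $\det E_\ell=\mathcal O(-1)$ and $H^0(E_\ell)=0$. Since $\operatorname{Pic}Z$ is generated by $\mathcal O(1)$, the bundle $E_\ell$ is stable. The associated structure group is $\mathrm{PU}(2)=\mathrm{SO}(3)$.

**Lemma 5.2.** *The bundle $E_\ell$ determines $\ell$. The construction (5.1) identifies the small deformations of $(Z,\ell)$ with those of $(Z,E_\ell)$, and likewise the infinitesimal deformations.*

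*Proof.* The restriction sequence of $\ell$ shows that $\mathcal I_\ell(1)$ has no higher cohomology. So (5.1) gives $H^i(E_\ell)=0$ for $i\le2$ and $h^3(E_\ell)=3$. By Serre duality, $h^0(E_\ell^*)=3$ and $E_\ell^*$ has no higher cohomology. Thus the map $E_\ell\to\mathcal O^{\oplus3}$ is given by a basis of $H^0(E_\ell^*)$, and $\ell$ is its degeneracy locus.

By the vanishing of higher cohomology, this map extends to any deformation $(Z',E')$, uniquely up to a change of basis. Its $2\times2$ minors are three independent linear forms, which define a line $\ell'\subset\mathbb{CP}^4$. The original degeneracy locus is smooth of the expected codimension, so it deforms flatly with the map. The deformed locus is $\ell'\cap Z'$, and hence $\ell'\subset Z'$. The Hilbert–Burch theorem gives $E'\cong E_{\ell'}$. This construction is inverse to (5.1). ∎

The curve $M$ is provided by the following result.

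**Theorem 5.3** ([Mus13], see also [COGS12]). *For general $\lambda\in\mathbb C$, the Hilbert scheme of lines on the quintic*
$$Z_0=\{z_0^5+z_1^5+z_2^5+z_3^5+z_4^5-5\lambda z_0z_1z_2z_3z_4=0\}$$
*is the disjoint union of $375$ points and two smooth curves of genus $626$.*

Let $M$ be one of these curves. By Lemma 5.2 it is a smooth connected component of the moduli space of stable bundles on $Z_0$. Let $S$ be the space of all quintic polynomials, and define $Z_s$ by adding $s$ to the equation of $Z_0$. Then Assumption 3.1 holds.

**Lemma 5.4.** *The linear system $\{\alpha_\sigma:\sigma\in S\}$ on $M$ has no base points.*

*Proof.* Let $\ell\in M$. The normal bundle sequence gives an exact sequence
$$0\to H^0(N_{\ell/Z_0})\to H^0(\mathcal O_\ell(1))^{\oplus3}\to H^0(\mathcal O_\ell(5)).$$
The three spaces have dimensions $1$, $6$ and $6$, so the last map is not surjective. The line $\ell$ extends to first order in the direction $\sigma$ if and only if $\sigma|_\ell$ lies in its image. Every section of $\mathcal O_\ell(5)$ is the restriction of a quintic polynomial, so there is a $\sigma$ for which $\ell$ does not extend. By Lemma 5.2 and Proposition 3.3, this $\alpha_\sigma$ does not vanish at $\ell$. ∎

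### 5.2 The Resulting Instantons

**Corollary 5.5.** *There is a non-empty open set, in the classical topology, of smooth quintics $Z$ containing lines $\ell_1,\dots,\ell_{1250}$ for which the bundles $E_{\ell_i}$ are rigid and their HYM connections $A_i$ have the following properties.*

1. *For a dense set of phases there is a regular $G_2$-instanton with structure group $\mathrm{SO}(3)$ on $\mathbb R\times Z$ from some $A_i$ to some $A_j$ with $i\ne j$.*
2. *Taking all phases together, there are at least $cL^2$ inequivalent regular $G_2$-instantons of energy at most $L$ between the $A_i$, for some $c=c(Z)>0$ and all large $L$.*
3. *There are $i\neq j$ and a topological class of paths from $A_i$ to $A_j$ which contains exactly one $G_2$-instanton up to equivalence. This instanton is regular.*

*Proof.* By Lemma 5.4 and Bertini's theorem, $\alpha_\sigma$ has only simple zeros for $\sigma$ in a dense open set. There are then $2\cdot626-2=1250$ of them.

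The linear system contains a pencil without base points. The resulting map $M\to\mathbb{CP}^1$ is ramified, so for some unit vector $\sigma_0$ the form $\alpha_{\sigma_0}$ is non-zero and has a multiple zero. Choose a closed disc $U\subset M$ around this zero which contains no other zeros. There is $d>0$ such that, for $\sigma$ close to $\sigma_0$, the zeros of $\alpha_\sigma$ in $U$ have distance less than $d/2$ from each other and more than $2d$ from $\partial U$, in the metric $|\alpha_\sigma|$. Let $K$ be a small closed ball of such unit vectors for which all zeros are simple. Then $U$ contains at least two zeros for each $\sigma\in K$.

We apply Theorem 4.12. The points $\varepsilon\sigma$ with $\sigma$ in the interior of $K$ and $0<\varepsilon<\varepsilon_0$ form an open subset of $S$. For small $\varepsilon_0$, the bundles defined by the $A_i$ are small deformations of bundles in $M$, so they come from lines by Lemma 5.2. Claims (1) and (2) follow from Lemma 2.12 and Theorem 2.11(2).

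For (3), decrease $\varepsilon_0$ so that $\varepsilon_0d\le e_0$, and view $U$ as a disc in $\Sigma_s$ using Proposition 4.10(3). Let $p_i,p_j$ be a closest pair of distinct cone points in $U$. For small $\varepsilon_0$ their distance is less than $\varepsilon d$, and every path of length at most $\varepsilon d$ starting at $p_i$ stays in $U$. A shortest path from $p_i$ to $p_j$ is therefore a saddle connection. Any other saddle connection from $p_i$ to $p_j$ of the same length lies in $U$, so it is homotopic to the first one and hence equal to it.

Let $\mathbb A$ be the corresponding regular instanton. By (2.8), every instanton in its topological class has the same energy, which is at most $e_0$. By Theorem 4.12(2), it is equivalent to $\mathbb A$. ∎
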